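# Does a body moving steadily in deep water leave a periodic wave train behind it?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear theory predicts that a two-dimensional pressure patch or submerged body moving at constant speed has calm water ahead of it and a periodic wave train behind it. For the exact free boundary problem, flows of this kind have been constructed in finite depth, by methods that rely on a spectral gap. Deep water has no such gap, and two questions have remained open there: whether a steady nonlinear flow exists, and how it behaves far downstream. We answer both for weak disturbances. First, we prove existence for every small surface pressure and for every body, of arbitrary smooth shape, that is small or deeply submerged. The proof cuts off the nonlinearity far downstream and controls the truncated problem by the flow force across a vertical line. Second, we show that the wake of a small solution with nonzero drag is never asymptotically periodic. It approaches a Stokes wave, determined by the drag, only after a phase shift $\beta\log x$. We compute $\beta$ exactly, and show that the elevation ahead of the disturbance decays like $1/|x|$. Lamb's drag formula for a submerged circular cylinder is justified for the nonlinear problem.

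## 1 Introduction

The wave resistance problem asks for the steady flow, and the drag, produced by a disturbance that moves at constant speed on or below the surface of a heavy fluid. Its solution is selected by a radiation condition: there are no waves upstream. This paper treats the two-dimensional problem in water of infinite depth, with the exact conditions on the free surface.

The linearized problem is classical. Kelvin's solution for a moving pressure and Lamb's solution for a submerged cylinder are described in [7, Chapter IX], and the mathematical theory is presented in [6]. Tuck [18] and Salvesen [17] computed formal nonlinear corrections. Maklakov and Petrov [11] expressed the drag through the downstream waves, taking for granted that these exist and are periodic.

The rigorous nonlinear theory has been developed for finite depth. Beale [1] constructed the waves generated by a small pressure, and Nalimov [13] those generated by an uneven bottom. Mielke [12] treated localized perturbations by a centre manifold reduction. Pagani and Pierotti solved the problem for a slender submerged cylinder at supercritical speed [14] and for a thin semisubmerged body at subcritical speed [15]. Large pressure-driven waves in supercritical flow were obtained by Wheeler [19] and, recently, by Chu, Wang and Zhang [4].

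In infinite depth the linearized spatial evolution has essential spectrum through the origin, so the usual centre manifold reduction does not apply. The closest work known to us is that of Iooss, Lombardi and Sun [5] and Lombardi and Iooss [9]. They constructed unforced, symmetric waves in two fluid layers, one of them infinitely deep, that approach periodic waves at both ends. We know of no existence theorem for a nonlinear wake on deep water, even for a small pressure.

We prove such a theorem (Theorem 4.2) and determine the far field (Theorem 5.2). If the drag is not zero, the surface $\eta$ satisfies
$$
\eta(x)=\eta_a(x+\beta\log x+x_0)+O(x^{-1/2})\quad(x\to+\infty),\qquad 
\eta(x)=\frac{I_a}{\pi|x|}+O(|x|^{-3/2})\quad(x\to-\infty).
$$
Here $\eta_a$ is a Stokes wave of amplitude $a>0$, $I_a\sim a^2/2$ is its mass transport, and $\beta\sim-a^2/\pi$. So the customary requirement that the wake become periodic cannot be met by a small wave-making flow.

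The cause is the mass carried by the waves, which is released where the wave train begins and drives a current of size $I_a/(\pi|x|)$. This current is a steady form of the return flow of Longuet-Higgins and Stewart [10]. Its effect ahead of the body is related to Benjamin's upstream influence [2].

Section 2 formulates the problem and recalls the Stokes waves. Section 3 collects linear estimates and introduces the flow force. Existence is proved in Section 4 and the logarithmic drift in Section 5. Two examples are worked out in Section 6.

## 2 Problem description

We move with the disturbance and choose units in which the speed of the stream, gravity and density equal $1$. Let $z=x_1+ix_2$. The data are a surface pressure $p(x_1)$, a body $B$ and a circulation $\Gamma$. We seek a surface $x_2=\eta(x_1)$ and a stream function $\psi$ such that
$$
\begin{aligned}
&\Delta\psi=0\quad\text{in }\{x_2<\eta(x_1)\}\setminus B,\\
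&\psi=0,\qquad \tfrac12|\nabla\psi|^2+\eta+p=\tfrac12\quad\text{on }x_2=\eta(x_1),\\
&\psi\text{ is constant on }\partial B\text{ and has circulation }\Gamma\text{ around }B,\\
&\nabla\psi\to(0,1)\text{ as }x_2\to-\infty\text{ or }x_1\to-\infty,\qquad \eta(-\infty)=0 .
\end{aligned}\tag{2.1}
$$
The drag $\mathcal D$ is the horizontal pressure force on $B$ minus $\int p\,\eta'\,dx_1$.

Fix $\ell\ge1$. We assume that $p\in C^1(\mathbb R)$ is supported in $[-\ell,\ell]$. The body is the closure of a smooth Jordan domain contained in the disc $|z+ih|\le\delta$, with $h\ge1/\ell$. The strength of the disturbance is
$$
\varepsilon=\|p\|_{C^1}+(\delta^2+|\Gamma|h)\,h^{-1/2},
$$
where $\delta=\Gamma=0$ if there is no body.

**Remark 2.1.** For $p=0$ and $\Gamma=0$, the parameter $\varepsilon$ is small for a small body at a given depth. It is also small for any given body that lies deep enough. The shape of the body is not restricted.

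Constants in $\lesssim$ depend only on $\ell$ unless stated otherwise. Put
$$
\langle t\rangle=1+|t|,\qquad \tau(t)=\langle t\rangle^{-3/2},\qquad \varpi(t)=\frac1{1+\max(0,-t)} .
$$
We use the local norms $[\phi]_t=\|\phi\|_{L^2(t-1,t+1)}$ and $[\phi]_{1,t}=[\phi]_t+[\phi']_t$, and set
$$
\|y\|_{\rm ul}=\sup_t\big([y]_t+[y']_{1,t}\big),\qquad 
\|y\|_X=\sup_t\big(\varpi(t)^{-1}[y]_t+\varpi(t)^{-3/2}[y']_{1,t}\big).
$$

We describe the surface in conformal variables. Let $\Pi$ be the lower half-plane, with points $\zeta=\xi-iv$, $v>0$. For a bounded real function $y$, let
$$
\mathcal Cy(\zeta)=-\frac1\pi\int_{\mathbb R}\frac{y(\sigma)}{(\sigma-\zeta)^2}\,d\sigma .
$$
Suppose $\|y\|_{\rm ul}\le r$, so that $y\in C^{1,1/2}$. Then $\mathcal Cy$ is holomorphic in $\Pi$ and continuous up to $\mathbb R$, where it equals $|D|y+iy'$. Here $|D|$ is the multiplier with symbol $|k|$. Moreover, $|\mathcal Cy(\xi-iv)|\lesssim r/\langle v\rangle$.

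Define $z(\zeta)$ by $z'=1+\mathcal Cy$ and $z(0)=iy(0)$. For small $r$ this is a bi-Lipschitz conformal map of $\Pi$ onto the region below a graph $\eta$, parametrized by $z(\xi)=x(\xi)+iy(\xi)$.

Let $W$ be the complex potential in $\Pi\setminus z^{-1}(B)$ that has $\mathbb R$ and the boundary of the body as streamlines, has circulation $\Gamma$, and satisfies $W'=1+O(|\zeta|^{-2})$ at infinity. We normalize $\operatorname{Im}W=0$ on $\mathbb R$. For $\psi=\operatorname{Im}W\circ z^{-1}$, Bernoulli's condition becomes
$$
(1-2y)|z'|^2=1+F,\qquad F=F[y]:=W'^2-1+\frac{2p(x)W'^2}{1-2y-2p(x)}\quad\text{on }\mathbb R. \tag{2.2}
$$
The disturbance enters the rest of the argument only through the following lemma, which is proved in Appendix A.

**Lemma 2.1.** *Let $\|y\|_{\rm ul}\le r$, with $r$ and $\varepsilon$ sufficiently small.*

1. *$F[y]$ is well defined, $|F|\lesssim\varepsilon\tau$ and $|F'|\lesssim\varepsilon\langle\xi\rangle^{-5/2}$.*
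2. *If $\|y_j\|_{\rm ul}\le r$ and $y_j\to y$ in $C^1_{\rm loc}$, then $F[y_j]\to F[y]$ pointwise.*
3. *If $y$ solves (2.2) and $y(-\infty)=0$, then $(\eta,\psi)$ solves (2.1), and*
$$\mathcal D=-\frac12\int_{\mathbb R}\frac{Fy'}{|z'|^2}\,d\xi .$$

Since $|z'|^2=(1+|D|y)^2+y'^2$, equation (2.2) is equivalent to
$$
|D|y-y=G[y]:=\Big(\frac{1+F}{1-2y}-y'^2\Big)^{1/2}-1-y=g(y,y')+f. \tag{2.3}
$$
Here $g$ is the value of this expression for $F=0$. It is smooth, with $g(y,y')=\frac32y^2-\frac12y'^2+\text{cubic terms}$. The remainder $f$ is $F$ times a smooth function of $(y,y',F)$ that equals $\frac12$ at the origin.

We use the classical existence theorem for small Stokes waves [8]; see also [3].

**Theorem 2.2.** *There are smooth functions $k_\alpha$ and $Y_\alpha(\theta)$, defined for small real $\alpha$, such that $y=Y_\alpha(k_\alpha\xi)$ solves (2.2) with $F=0$. The function $Y_\alpha$ is even and $2\pi$-periodic, and*
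$$
Y_\alpha=\alpha\cos\theta+O(\alpha^2),\qquad Y_{-\alpha}(\theta)=Y_\alpha(\theta+\pi),\qquad k_{-\alpha}=k_\alpha,\qquad k_0=1 .
$$

We write $z_\alpha(\xi)=\xi+X_\alpha(k_\alpha\xi)+iY_\alpha(k_\alpha\xi)$ for the corresponding map, where $X_\alpha$ is periodic, and $\eta_\alpha$ for the physical profile. Let $-I_\alpha$ be the mean of $Y_\alpha$. Averaging (2.3) gives $I_\alpha=\alpha^2/2+O(\alpha^4)$.

Our plan is as follows. We split $y$ into a resonant part, governed by a forced oscillator, and a nonresonant part. The flow force bounds the resonant part uniformly along the surface, and this yields existence. We then compare $y$ near each point with a Stokes wave riding on a weak current, and show that the error is integrable.

## 3 The linear operator and the flow force

Let $R=(1+|D|)^{-1}$. It is convolution with the positive kernel
$$\frac1\pi\int_0^\infty \frac{e^{-v}v}{v^2+\xi^2}\,dv ,$$
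which has integral $1$. For $|\xi|\ge\frac12$ the kernel is $O(\xi^{-2})$ and its derivative is $O(|\xi|^{-3})$.

Fix an even real Schwartz function $\rho$ whose Fourier transform equals $1$ near $0$ and is supported in $[-\frac12,\frac12]$. Put
$$
\phi^\flat=\rho*\phi,\quad \phi^\sharp=\phi-\phi^\flat,\quad 
\|\phi\|_{*,t}=\|\mathcal C\phi(t-i\,\cdot)\|_{L^2(0,\infty)},\quad 
\mathcal K\phi(t)=\int\langle t-\sigma\rangle^{-3/2}\phi(\sigma)\,d\sigma .
$$
Note that $\mathcal K\tau\lesssim\tau$ and that $\mathcal K^2\lesssim\mathcal K$ on nonnegative functions.

**Lemma 3.1.** *For bounded $\phi$ and every $t$,*
$$
[R\phi]_t\lesssim\int\frac{[\phi]_\sigma\,d\sigma}{\langle t-\sigma\rangle^{2}},\qquad
[(R\phi)']_t\lesssim\int\frac{[\phi]_\sigma\,d\sigma}{\langle t-\sigma\rangle^{3}},\qquad
\|\phi\|_{*,t}\lesssim\int\frac{[\phi]_{1,\sigma}\,d\sigma}{\langle t-\sigma\rangle^{3/2}}, \tag{3.1}
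$$
$$
|\phi^\flat(t)|+|(\phi^\flat)'(t)|+[R\phi^\sharp]_{1,t}\lesssim\int\frac{[\phi]_\sigma\,d\sigma}{\langle t-\sigma\rangle^{4}},\qquad
\|\phi^\sharp\|_{*,t}\lesssim\int\frac{[\phi]_{1,\sigma}\,d\sigma}{\langle t-\sigma\rangle^{4}}. \tag{3.2}
$$

*Proof.* The bounds for $\phi^\flat$ are immediate. For the others, use a smooth cut-off to write $\phi=\phi_0+\phi_1$, with $\phi_0$ supported in $(t-2,t+2)$ and $\phi_1=0$ on $(t-\frac32,t+\frac32)$.

The operators $R$, $\partial R$ and $\sharp$ are bounded on $L^2(\mathbb R)$. Also
$$|\mathcal C\phi_0(t-iv)|\lesssim\int\frac{|\phi_0'(\sigma)|}{|\sigma-t|+v}\,d\sigma ,$$
so Hilbert's inequality gives $\|\phi_0\|_{*,t}\lesssim\|\phi_0'\|_{L^2}$. The same argument applies to $\phi_0^\sharp$. This settles the contribution of $\phi_0$.

For $\phi_1$ we use the kernels. The $L^2(dv)$ norm of $(|\sigma-t|+v)^{-2}$ is a multiple of $|\sigma-t|^{-3/2}$. Together with the kernel bounds for $R$, this gives (3.1).

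In (3.2) the symbols are $(1-\hat\rho)/(1+|k|)$ and $2|k|e^{-v|k|}(1-\hat\rho)\mathbf 1_{k<0}$. They are smooth and vanish near $k=0$. Integration by parts shows that the first kernel and its derivative are $O(\xi^{-4})$ for $|\xi|\ge\frac12$, and that the second kernel is $O(e^{-cv}\xi^{-4})$ there. ∎

**Lemma 3.2.** *Let $\sup_t[G]_{1,t}<\infty$. A function $y$ with $\|y\|_{\rm ul}<\infty$ solves $|D|y-y=G$ if and only if*
$$
y=\operatorname{Re}A+RG,\qquad A'=-iA-2iG \tag{3.3}
$$
*for a bounded function $A$. In that case $A=u+iu'$ with $u=2Ry$.*

*Proof.* The equation for $A$ says that $u=\operatorname{Re}A$ satisfies $u'=\operatorname{Im}A$ and $u''+u=-2G$. We use the identities
$$R(|D|-1)=1-2R,\qquad R(\partial^2+1)=1-|D| .$$
They are valid on bounded functions, because all the kernels become integrable after mollification.

If $|D|y-y=G$, then $u=2Ry=y-RG$ satisfies $u''+u=-2G$. Conversely, $u''+u=-2G$ implies $(|D|-1)u=2RG$, while $(|D|-1)RG=G-2RG$. ∎

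We now introduce a deep-water form of the flow force of Benjamin and Lighthill [16]. With $q(\omega)=\omega^2/(1+\omega)$, let
$$
\Phi(t)=\frac12y(t)^2-\frac12\operatorname{Re}\int_0^\infty q\big(\mathcal Cy(t-iv)\big)\,dv .
$$
For functions $\omega,\tilde\omega$ bounded by $\frac12$ we shall use
$$
\int_0^\infty|q(\omega)-q(\tilde\omega)|\,dv\lesssim\big(\|\omega\|_{L^2}+\|\tilde\omega\|_{L^2}\big)\|\omega-\tilde\omega\|_{L^2}. \tag{3.4}
$$

**Lemma 3.3.** *Let $\|y\|_{\rm ul}$ be small. On every interval where (2.2) holds,*
$$
\Phi'=-\frac{Fy'}{2|z'|^2}=-\frac{F}{2(1+F)}\,(y-y^2)' . \tag{3.5}
$$
*If $y(-\infty)=0$, then $\Phi(-\infty)=0$.*

*Proof.* The function $q(\mathcal Cy)=z'-2+1/z'$ is holomorphic and $O(\langle v\rangle^{-2})$. By the Cauchy–Riemann equations, the derivative of the real part of its integral is
$$\operatorname{Im}q(\mathcal Cy(t))=y'-y'/|z'|^2 .$$
By (2.2), this equals $2yy'+Fy'/|z'|^2$, which proves (3.5). The last assertion follows by dominated convergence. ∎

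In particular, the Stokes wave has a constant flow force $\Phi_\alpha$. It is smooth and even in $\alpha$, and $\Phi_\alpha=\alpha^2/4+O(\alpha^4)$.

## 4 Existence of the steady flow

Let $r=\Lambda\varepsilon$ and $m=r^2+\varepsilon$. By taking first $\Lambda$ large and then $\varepsilon$ small, we can make both $r$ and $m/r$ as small as we wish. The constants below do not depend on $\Lambda$.

The ball $\mathcal B=\{\|y\|_X\le r\}$ is convex and compact in $C^1_{\rm loc}(\mathbb R)$. Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Write $\chi_L=\chi(\cdot-L)$.

Let $y\in\mathcal B$ and $L\ge0$. Since $g$ vanishes to second order, Lemma 2.1 shows that both $\phi=G[y]$ and $\phi=\chi_LG[y]$ satisfy
$$
|\phi|\lesssim m\varpi^{3/2},\qquad[\phi']_t\lesssim m\varpi(t)^{5/2}. \tag{4.1}
$$
For such $\phi$ define
$$
A_\phi(\xi)=-2i\int_{-\infty}^\xi e^{-i(\xi-\sigma)}\phi(\sigma)\,d\sigma,\qquad T\phi=\operatorname{Re}A_\phi+R\phi .
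$$
An integration by parts gives
$$
|A_\phi(\xi)|\le2|\phi(\xi)|+2\int_{-\infty}^\xi|\phi'|\lesssim m\varpi(\xi)^{3/2}\qquad(\xi\le0). \tag{4.2}
$$
By (3.1), applied to $\phi$ and to $\phi'$, we have $\|R\phi\|_X\lesssim m$. The first two derivatives of $\operatorname{Re}A_\phi$ are $\operatorname{Im}A_\phi$ and $-\operatorname{Re}A_\phi-2\phi$. Hence
$$
\|T\phi\|_X\le C_0\big(m+\sup|A_\phi|\big). \tag{4.3}
$$

The difficulty is that $A_{G[y]}$ may grow downstream. We therefore switch off the right-hand side before it becomes too large. Put $r_1=r/(2C_0)$ and fix an integer $n\ge1$. Define $L(y)>0$ by
$$
\sup_{\xi\le L}|A_{G[y]}(\xi)|+\frac Ln=r_1 . \tag{4.4}
$$
The left-hand side is continuous, strictly increasing and unbounded in $L$. At $L=0$ it is less than $r_1$, by (4.2). So $L(y)$ is well defined, and $L(y)\le nr_1$.

Consider the map
$$\mathcal T_n(y)=T\big(\chi_{L(y)}G[y]\big).$$
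For $\phi=\chi_{L(y)}G[y]$ we have $\sup|A_\phi|\le r_1+Cm$, because $|A_\phi|$ changes by $O(m)$ on $[L,L+1]$ and is constant afterwards. By (4.3), $\mathcal T_n$ maps $\mathcal B$ into itself.

The map is also continuous. If $y_j\to y$ in $\mathcal B$, then $G[y_j]\to G[y]$ pointwise, with the bound (4.1). Hence $A_{G[y_j]}\to A_{G[y]}$ uniformly on every half-line $(-\infty,c]$, and $L(y_j)\to L(y)$. It follows that $\mathcal T_n(y_j)\to\mathcal T_n(y)$ pointwise, and by compactness in $C^1_{\rm loc}$. The Schauder–Tychonoff theorem now gives a fixed point $y_n\in\mathcal B$.

**Lemma 4.1.** *If $m/r$ and $r$ are sufficiently small, then $L(y_n)\ge nr_1/2$ for every $n$.*

*Proof.* Write $y=y_n$, $L=L(y)$, $\phi=\chi_LG[y]$ and $A=A_\phi$. By Lemma 3.2, $y$ solves (2.2) on $(-\infty,L]$. Lemma 3.3 therefore gives
$$|\Phi(t)|\lesssim\varepsilon r\qquad(t\le L).$$

Fix $t\le L$, and compare $y$ with the linear wave $y_0(\xi)=\operatorname{Re}\big(A(t)e^{-i(\xi-t)}\big)$. Since $|A'+iA|\lesssim m$ and $\|R\phi\|_X\lesssim m$,
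$$
|y(t)-y_0(t)|\lesssim m,\qquad[y-y_0]_{1,\sigma}\lesssim\min\big(m\langle\sigma-t\rangle,\,r\big).
$$
By (3.1), $\|y-y_0\|_{*,t}\lesssim(mr)^{1/2}$. Moreover, $\mathcal Cy_0(t-iv)=A(t)e^{-v}$. Thus (3.4) gives
$$
\Phi(t)=\tfrac12\big(\operatorname{Re}A(t)\big)^2-\tfrac14\operatorname{Re}\big(A(t)^2\big)+O(r^{3/2}m^{1/2})
=\tfrac14|A(t)|^2+O(r^{3/2}m^{1/2}).
$$
It follows that $\sup_{t\le L}|A(t)|^2\lesssim r^2(m/r)^{1/2}$, which is at most $r_1^2/4$ when $m/r$ is small. Since $A=A_{G[y]}$ on $(-\infty,L]$, the claim follows from (4.4). ∎

A subsequence of $y_n$ converges in $C^1_{\rm loc}$ to some $y\in\mathcal B$. Since $L(y_n)\to\infty$, dominated convergence gives $y=TG[y]$ and $|A_{G[y]}|\le r_1$. By Lemma 3.2, $y$ solves (2.3) on the whole line. With Lemma 2.1, we have proved the first main result.

**Theorem 4.2.** *For each $\ell\ge1$ there are $\varepsilon_0,\Lambda>0$ such that problem (2.1) has a solution whenever $\varepsilon\le\varepsilon_0$. It is given by a solution $y$ of (2.2) with $\|y\|_X\le\Lambda\varepsilon$.*

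## 5 A logarithmically drifting wake

In this section $y$ is any solution of (2.2) with $y(-\infty)=0$, $\|y\|_{\rm ul}\le r$ and $\varepsilon\le r$, where $r$ is a small constant. Let $A$ be as in Lemma 3.2, so that $|A|\lesssim r$.

### 5.1 Stokes waves on a weak current

Let $Z=\alpha e^{-i\theta}$ and $b\in\mathbb R$ be small, with $\alpha\ge0$. Put $U=1/(1+b)$, $\kappa=k_\alpha U^{-3}$ and
$$
s(\xi)=s(\xi;Z,b)=\tfrac12(1-U^2)+U^2Y_\alpha(\theta+\kappa\xi).
$$
This is a Stokes wave rescaled to a stream of speed $U$. Indeed,
$$
1+b+\mathcal Cs(\zeta)=U^{-1}z_\alpha'\big(U^{-3}\zeta+\theta/k_\alpha\big), \tag{5.1}
$$
and therefore $(1-2s)|1+b+\mathcal Cs|^2=1$ on $\mathbb R$. Equivalently,
$$|D|s-s=g(s,s')-b .$$
The mean of $s$ is
$$\mathfrak m(\alpha,b)=\tfrac12(1-U^2)-U^2I_\alpha ,$$
and the mean of $g(s,s')$ is $b-\mathfrak m(\alpha,b)$. Lemma 3.2 gives
$$
s=\operatorname{Re}A_s+Rg(s,s')+b,\qquad A_s'=-iA_s-2ig(s,s'), \tag{5.2}
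$$
where $A_s=2Rs-2b+2iRs'$.

Define
$$P(Z,b)=(s(0),s'(0)),\qquad \mathcal A(Z,b)=A_s(0).$$
These maps are $C^1$ near the origin. To see this, write $Y_\alpha(\theta)=\alpha\cos\theta+\alpha^2\tilde Y(\alpha,\theta)$ with $\tilde Y$ smooth, and note that $R$ multiplies the $j$-th harmonic of $s$ by $(1+\kappa|j|)^{-1}$. The same observation gives $\mathcal A(Z,b)=Z+O(|Z|^2+b^2)$. Translating $s$ by $\xi$ replaces $Z$ by $e^{-i\kappa\xi}Z$.

We also need the flow force of these waves:
$$
\begin{aligned}
\Phi^*(\alpha,b)&:=\tfrac12s(t)^2-\tfrac12\operatorname{Re}\int_0^\infty\big(q(b+\mathcal Cs(t-iv))-q(b)\big)\,dv\\
&\phantom{:}=U^4\Phi_\alpha-\tfrac12U^2(1-U^2)I_\alpha+\tfrac18(1-U^2)^2 .
\end{aligned}\tag{5.3}
$$
To verify the second line, note that by (5.1) the integrand equals
$$U\,q(z_\alpha'-1)+(U^{-1}-U)(z_\alpha'-1).$$
Now rescale $v$ by $U^3$ and use $\operatorname{Re}\int_0^\infty(z_\alpha'-1)\,dv=Y_\alpha+I_\alpha$. The last identity holds because $\operatorname{Im}(z_\alpha-\zeta)$ tends to the mean $-I_\alpha$ at great depth.

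Both $\mathfrak m$ and $\Phi^*$ are smooth and even in $\alpha$. Near the origin, $\mathfrak m$ is Lipschitz in $\alpha^2$, and $\partial\Phi^*/\partial(\alpha^2)\ge\frac15$.

### 5.2 Comparison with a slowly varying wave

Define $a\ge0$ by $\Phi_a=\max(\mathcal D,0)$. Since $|\mathcal D|\lesssim r^2$, we have $a\lesssim r$. Write $I=I_a$, and put
$$
a_1=\frac{4\Phi_a+I}{\Phi'_a}=O(a),\qquad 
b(\xi)=-\frac I\pi\,\frac{\xi}{1+\xi^2},\qquad 
\bar\alpha(\xi)=(1-\chi(\xi))\big(a+a_1b(\xi)\big).
$$
Here $\Phi_a'$ is the derivative with respect to the amplitude, and $a_1=0$ if $a=0$. By (5.3), $\partial_b\Phi^*(a,0)=-(4\Phi_a+I)$. Hence
$$
\Phi^*(\bar\alpha(t),b(t))=\Phi_a\mathbf 1_{t>0}+O(t^{-2})\qquad(|t|\ge1). \tag{5.4}
$$
Let $M=\mathfrak m(\bar\alpha,b)$ and $N=b-M$. Both functions vanish at $-\infty$, and $N(+\infty)=-M(+\infty)=I$.

Each of the functions $\phi=b,M,N$ satisfies $\phi'=O(\langle\xi\rangle^{-2})$ and $\phi''=O(\langle\xi\rangle^{-3})$. Integration by parts gives
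$$
\mathcal C\phi(\zeta)=\frac{\phi(+\infty)-\phi(-\infty)}{\pi\zeta}-\frac1{\pi\zeta}\int\frac{\sigma\phi'(\sigma)}{\sigma-\zeta}\,d\sigma .
$$
The last integral is $O(|\zeta|^{-1}\log(2+|\zeta|))$ for $|\zeta|\ge1$, uniformly up to the real axis. Therefore
$$
\mathcal CM(\zeta)=-\frac I{\pi\zeta}+O(|\zeta|^{-3/2})\qquad(|\zeta|\ge1). \tag{5.5}
$$
In the same way, $|D|N=-b+O(\tau)$ and $|D|b=O(\tau)$. Using $R-1=-R|D|$ twice, we get $RN=N+b+O(\tau)$. Since also $N'$ and $b'$ are $O(\tau)$,
$$
[RN-N-b]_{1,t}\lesssim\tau(t). \tag{5.6}
$$

By the inverse function theorem, the equation $\mathcal A(Z(\xi),b(\xi))=A(\xi)$ defines a $C^1$ function $Z$ with $|Z|\lesssim r$. We measure the errors by
$$
e=(y,y')-P(Z,b),\qquad E(t)=[e]_t,\qquad 
V(t)=\sup_{|\sigma-t|\le1}\big||Z(\sigma)|^2-\bar\alpha(\sigma)^2\big| .
$$
Both $E$ and $V$ are bounded. Covering $[t-1,t+1]$ by its two halves shows that $E\lesssim\mathcal KE$ and $V\lesssim\mathcal KV$.

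**Lemma 5.1.** *For a sufficiently small fixed $r$, we have $E+V\lesssim\tau$ and $\mathcal D=\Phi_a$.*

*Proof.* Until the last step, the constants are independent of $r$.

*Step 1: freezing the parameters.* Let $\kappa(\xi)$ be the value of $\kappa$ at $(|Z(\xi)|,b(\xi))$. By (5.2),
$$\partial_Z\mathcal A\,(-i\kappa Z)=-i\mathcal A-2ig(P),$$
where $\partial_Z$ denotes the real differential. Subtracting this from (3.3) gives
$$\partial_Z\mathcal A\,(Z'+i\kappa Z)=-2i\big(G-g(P)\big)-b'\partial_b\mathcal A .$$
Thus
$$
Z'=-i\kappa Z+\mu,\qquad|\mu|\lesssim r|e|+\tau . \tag{5.7}
$$

Fix $t$. Let $s^t(\xi)=s(\xi-t;Z(t),b(t))$ be the frozen wave. Put
$$w=y-s^t,\qquad g^t=g(s^t,(s^t)'),\qquad Z^t(\xi)=e^{-i\kappa(t)(\xi-t)}Z(t).$$
By (5.7), the changes of $|Z|$, $b$ and $\kappa$ between $t$ and $\xi$ are bounded by a multiple of $\big|\int_t^\xi(r|e|+\tau)\big|$. Integrating (5.7), we find
$$
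|Z(\xi)-Z^t(\xi)|+|b(\xi)-b(t)|\lesssim\langle\xi-t\rangle\,\Big|\int_t^\xi(r|e|+\tau)\Big| . \tag{5.8}
$$
Now $(w,w')=e+P(Z,b)-P(Z^t,b(t))$ and $|G-g^t|\lesssim r(|w|+|w'|)+\tau$. Fubini's theorem yields
$$
\int\frac{[w]_{1,\sigma}\,d\sigma}{\langle t-\sigma\rangle^4}\lesssim\mathcal KE(t)+\tau(t),\qquad
\int\frac{[G-g^t]_\sigma\,d\sigma}{\langle t-\sigma\rangle^4}\lesssim r\mathcal KE(t)+\tau(t). \tag{5.9}
$$

*Step 2: low frequencies.* Put $\mathfrak m^t=\mathfrak m(|Z(t)|,b(t))$, so that $|\mathfrak m^t-M(t)|\lesssim V(t)$. Since $\kappa>\frac12$, the operator $\flat$ removes every nonconstant harmonic of the frozen wave. Hence $(s^t)^\flat=\mathfrak m^t$ and $(g^t)^\flat=b(t)-\mathfrak m^t$. Evaluating at $t$ and using (3.2) and (5.9), we obtain on the whole line
$$
|y^\flat-M|+|(y^\flat-M)'|\lesssim\mathcal K(E+V)+\tau,\qquad
|G^\flat-N|\lesssim\mathcal K(rE+V)+\tau . \tag{5.10}
$$

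*Step 3: the estimate for $E$.* Subtracting (5.2) from (3.3) gives
$$
w=\operatorname{Re}(A-A_{s^t})+R(G-g^t)^\sharp+R(G^\flat-N)+\big\{RN-(b(t)-\mathfrak m^t)-b(t)\big\}.
$$
We estimate the four terms in the norm $[\,\cdot\,]_{1,t}$.

- The first has derivative $\operatorname{Im}(A-A_{s^t})$, and $A-A_{s^t}=\mathcal A(Z,b)-\mathcal A(Z^t,b(t))$. By (5.8) it is $\lesssim r\mathcal KE+\tau$.
- The second has the same bound, by (3.2) and (5.9).
- The third is $\lesssim\mathcal K(rE+V)+\tau$, by (3.1) and (5.10).
- The fourth is $\lesssim V+\tau$, by (5.6) and $N(t)=b(t)-M(t)$.

By (5.8), $E(t)\lesssim[w]_{1,t}+r\mathcal KE(t)+\tau(t)$. Hence
$$
E\lesssim r\mathcal KE+\mathcal KV+\tau . \tag{5.11}
$$

*Step 4: the estimate for $V$.* Let $|t|\ge1$. Up to a constant, $y=s^t+M+\phi$ with $\phi=w^\sharp+(y^\flat-M)$. Lemma 3.1, (5.9) and (5.10) give
$$|w(t)|+\|\phi\|_{*,t}\lesssim\mathcal K(E+V)(t)+\tau(t).$$
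The functions $y$, $s^t$ and $M$ are $O(r)$, both pointwise and in $\|\cdot\|_{*,t}$. Thus (3.4) implies
$$
2\Phi(t)=s^t(t)^2-\operatorname{Re}\int_0^\infty q(\mathcal Cs^t+\mathcal CM)\,dv+O\big(r\mathcal K(E+V)+\tau\big),
$$
with the integrand evaluated at $t-iv$.

Split the integrand into $q(\mathcal Cs^t+\mathcal CM)-q(\mathcal CM)$ and $q(\mathcal CM)$. We have $|\mathcal Cs^t|\lesssim e^{-v/2}$, and (5.5) gives $|\mathcal CM-b(t)|\lesssim\langle v\rangle\tau(t)$. So $\mathcal CM$ may be replaced by $b(t)$ in the first part, at a cost $O(\tau)$ in the integral.

The second part is $I^2/(\pi\zeta)^2+O(|\zeta|^{-5/2})$. Since $\int_0^\infty(t-iv)^{-2}dv$ is purely imaginary, this part also contributes $O(\tau)$. By (5.3),
$$
\Phi(t)=\Phi^*(|Z(t)|,b(t))+O\big(r\mathcal K(E+V)+\tau\big). \tag{5.12}
$$

On the other hand, integrating the last expression in (3.5) by parts and using Lemma 2.1 gives
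$$\Phi(t)=\mathcal D\,\mathbf 1_{t>0}+O(\tau).$$
If $\mathcal D\ge0$, we compare (5.12) with (5.4) and use $\partial\Phi^*/\partial(\alpha^2)\ge\frac15$. This yields
$$
V\lesssim r\mathcal K(E+V)+\tau . \tag{5.13}
$$
If $\mathcal D<0$, then $a$, $b$ and $\bar\alpha$ vanish, and $|Z|^2\lesssim\Phi_{|Z|}\le\Phi_{|Z|}-\mathcal D\mathbf 1_{t>0}$. So (5.13) holds in this case too. For bounded $t$ it is trivial.

*Step 5: absorption.* By (5.11) and (5.13), the bounded function $H=\sqrt r\,E+V$ satisfies
$$H\le C\sqrt r\,\mathcal KH+C\tau .$$
The operator $\mathcal K$ is positive, and it is bounded on both $L^\infty$ and $\tau L^\infty$. For small $r$, iteration gives $H\lesssim\tau$.

Finally, let $t\to+\infty$ in (5.12). This gives $\mathcal D=\Phi^*(a,0)=\Phi_a$. ∎

### 5.3 The phase

From now on the constants may depend on the solution. Lemma 5.1 and (5.9) give the pointwise estimate
$$
y=\tfrac12(1-U^2)+U^2Y_{|Z|}(\theta)+O(\tau),\qquad Z=|Z|e^{-i\theta},\quad U=\frac1{1+b}. \tag{5.14}
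$$
If $a=0$, then $b=0$ and $|Z|^2\lesssim\tau$, so $y=O(|\xi|^{-3/4})$.

Suppose that $a>0$. For large $\xi$ we have $|Z|=a+a_1b+O(\tau)$, so $\theta$ can be chosen continuously. Since $[\mu]_t\lesssim\tau(t)$, equation (5.7) gives
$$
\theta'=k_{|Z|}(1+b)^3+O(|\mu|)=k_a+(3k_a+a_1k_a')\,b+O(|\mu|+\tau).
$$
Also $\int_0^\xi b=-(I/\pi)\log\xi+O(\xi^{-2})$. Therefore
$$
\frac{\theta}{k_a}=\xi-\frac I\pi\Big(3+\frac{a_1k_a'}{k_a}\Big)\log\xi+c_1+O(\xi^{-1/2}). \tag{5.15}
$$

We next return to the physical abscissa. We have $x'=1+y+G$, and $s+g(s,s')=b+|D|s$ for the frozen wave. Hence (5.1) and (5.7) give
$$
x'=1+b+U^2\kappa\,\partial_\theta X_{|Z|}(\theta)+O(|e|+\tau)
=1+b+\frac{d}{d\xi}\big(U^2X_{|Z|}(\theta)\big)+O(|e|+\tau).
$$
Integration yields
$$
x=\xi-\frac I\pi\log\xi+X_a(\theta)+c_2+O(\xi^{-1/2}). \tag{5.16}
$$
By (5.14),
$$y=Y_a(\theta)+O(\xi^{-1})=\eta_a\big(\theta/k_a+X_a(\theta)\big)+O(\xi^{-1}).$$
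Subtracting (5.16) from (5.15), we obtain
$$\theta/k_a+X_a(\theta)=x+\beta\log x+x_0+O(x^{-1/2}),$$
with $\beta$ as in (5.17) below.

Finally, suppose that $\|y\|_X\le r$. Then $A(-\infty)=0$, so $A=A_{G[y]}$, and (4.2) gives $|Z|\lesssim|A|+b^2\lesssim\tau$ for $\xi\le0$. Thus (5.14) reduces to $y=b+O(\tau)$ there. Moreover, $x'-1=y+G=O(1/|\xi|)$, so $x=\xi+O(\log|\xi|)$ as $\xi\to-\infty$. This completes the proof of the second main result.

**Theorem 5.2.** *For each $\ell\ge1$ there is $r>0$ with the following property. Let $\varepsilon\le r$, and let $y$ solve (2.2) with $\|y\|_{\rm ul}\le r$ and $y(-\infty)=0$. Then $\mathcal D\ge0$, and $\mathcal D=\Phi_a$ for a unique small $a\ge0$.*

1. *If $\mathcal D=0$, then $\eta(x)=O(x^{-3/4})$ as $x\to+\infty$.*
2. *If $\mathcal D>0$, then there is $x_0\in\mathbb R$ such that*
$$\eta(x)=\eta_a(x+\beta\log x+x_0)+O(x^{-1/2})\qquad(x\to+\infty),$$
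*where, with primes denoting derivatives in $a$,*
$$
\beta=-\frac{I_a}{\pi}\left(2+\frac{(4\Phi_a+I_a)\,k_a'}{k_a\,\Phi_a'}\right)=-\frac{a^2}{\pi}+O(a^4)<0 . \tag{5.17}
$$
3. *If $\|y\|_X\le r$, then*
$$\eta(x)=\frac{I_a}{\pi|x|}+O(|x|^{-3/2})\qquad(x\to-\infty).$$

*After decreasing $\varepsilon_0$, all of this applies to the solutions of Theorem 4.2.*

**Corollary 5.3.** *If $\mathcal D>0$, there is no periodic function $\eta_*$ such that $\eta-\eta_*\to0$ as $x\to+\infty$.*

*Proof.* Suppose that such an $\eta_*$ exists, with period $\lambda$. Then $\eta(x+\lambda)-\eta(x)\to0$. Since $\log(x+\lambda)-\log x\to0$, Theorem 5.2 forces $\eta_a$ to have period $\lambda$. Hence
$$\eta(j\lambda)=\eta_a\big(\beta\log(j\lambda)+x_0\big)+o(1)\qquad(j\to\infty).$$
The argument of $\eta_a$ is dense modulo $\lambda$, and $\eta_a$ is not constant. So this sequence has no limit, although it should tend to $\eta_*(0)$. ∎

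## 6 Examples

We now show that the drag is positive in the two classical cases. Let $y$ be a solution from Theorem 4.2, and put $\phi=F[y]/2$. Then $G-\phi=O(\varepsilon^2\varpi^{3/2})$, and therefore
$$[y'-(T\phi)']_t\lesssim\min(\varepsilon^2\langle t\rangle,\varepsilon).$$
Since $|\phi|\lesssim\varepsilon\tau$, Lemma 2.1 gives
$$\mathcal D=-\int\phi\,(T\phi)'\,d\xi+O(\varepsilon^{5/2}).$$
The operator $\partial R$ is skew-symmetric, so $R\phi$ contributes nothing. What remains is
$$
\mathcal D=2\iint_{\sigma<\xi}\phi(\xi)\phi(\sigma)\cos(\xi-\sigma)\,d\sigma\,d\xi+O(\varepsilon^{5/2})
=\Big|\int e^{i\xi}\phi\,d\xi\Big|^2+O(\varepsilon^{5/2}). \tag{6.1}
$$

**A moving pressure.** Suppose there is no body. Then $\phi$ is supported in a fixed interval, and $\phi=p+O(\varepsilon^2)$. Hence
$$\mathcal D=\Big|\int e^{ix}p(x)\,dx\Big|^2+O(\varepsilon^{5/2}),$$
which is the formula of linear theory. Every sufficiently small nonzero multiple of a profile $p_0$ with $\int e^{ix}p_0\,dx\ne0$ therefore produces a wake that is not asymptotically periodic.

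**A circular cylinder.** Let $B$ be the disc $|z+ih|\le\delta$, with $p=0$ and $\Gamma=0$. Fix $h$ and let $\delta\to0$, so that $\varepsilon=O(\delta^2)$. We use the notation of Appendix A.

The functions $\delta^{-1}\psi_1(\zeta_B+\delta\zeta)$ are uniformly bounded. Their inner boundaries converge smoothly to the unit circle, and their boundary values there are a constant minus $\operatorname{Im}\zeta$. Every limit is therefore a constant plus $\operatorname{Im}(1/\zeta)$. Formula (A.1) then gives
$$\phi=-2\delta^2\operatorname{Re}\,(\xi+ih)^{-2}+o(\delta^2)\quad\text{in }L^1(\mathbb R).$$
By (6.1) and Theorem 5.2,
$$
\mathcal D\sim4\pi^2\delta^4e^{-2h},\qquad a\sim4\pi\delta^2e^{-h},\qquad\beta\sim-16\pi\delta^4e^{-2h}.
$$
The first two relations are Lamb's formulas [7], now for the exact problem. The third has no counterpart in linear theory.

## 7 Conclusions and Discussions

We have proved that the nonlinear wave resistance problem on deep water is solvable for small pressures and for small or deeply submerged bodies of any smooth shape. The drag equals the flow force of a Stokes wave, and that wave describes the wake once a logarithmic phase shift is included. To leading order, the shift is $-(4\mathcal D/\pi)\log x$, and the upstream elevation of the constructed solutions is $2\mathcal D/(\pi|x|)$.

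Two questions are not settled here. We have not proved uniqueness, although Theorem 5.2 describes the wake of every small solution of (2.2) that is flat upstream. We have also not treated strong disturbances, for which the wake may approach the highest Stokes wave.

## Appendix A. The flow around the body

We prove Lemma 2.1. If there is no body, then $W(\zeta)=\zeta$, and the steps concerning the body are omitted.

Put $\zeta_B=z^{-1}(-ih)$ and $B'=z^{-1}(B)$. We have $|z'-1|\lesssim r$ and $\delta\le\varepsilon^{1/2}h^{1/4}$. For small $r$ and $\varepsilon$ it follows that
$$|\zeta_B+ih|\le h/10,\qquad\delta\le h/20,\qquad B'\subset\{|\zeta-\zeta_B|\le2\delta\}.$$

Let $\omega$ and $\varphi$ be the bounded harmonic functions in $\Pi\setminus B'$ that vanish on $\mathbb R$ and equal $1$ and $-\operatorname{Im}\zeta$, respectively, on $\partial B'$. Odd reflection shows that their gradients are $O(|\zeta|^{-2})$. By Hopf's lemma, $\omega$ has nonzero flux through $\partial B'$. We may therefore write
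$$\operatorname{Im}W=\operatorname{Im}\zeta+\psi_1+\psi_2,$$
where $\psi_1=\varphi+c\,\omega$ has zero flux, and $\psi_2$ is the multiple of $\omega$ with circulation $\Gamma$.

*Bounds.* The function $\psi_1$ vanishes somewhere on the connected curve $\partial B'$. Otherwise it would have one sign, and Hopf's lemma would give a nonzero flux through $\mathbb R$, hence also through $\partial B'$. Its oscillation on $\partial B'$ is at most $4\delta$, so $|\psi_1|\le4\delta$ everywhere.

Let $Q$ be the complex velocity associated with $\psi_1$. On the circle $|\zeta-\zeta_B|=4\delta$ we have $|Q|\lesssim1$ and $\oint Q\,d\zeta=0$. Reflection and Cauchy's formula give, for real $\xi$,
$$
Q(\xi)=-2\operatorname{Re}\frac1{2\pi i}\oint_{|\zeta-\zeta_B|=4\delta}Q(\zeta)\Big(\frac1{\zeta-\xi}-\frac1{\zeta_B-\xi}\Big)\,d\zeta . \tag{A.1}
$$
By Green's formula, $\psi_2$ is $\pm\Gamma$ times the Green potential, in $\Pi$, of a probability measure on $\partial B'$. Its normal derivative on $\mathbb R$ is thus $\pm\Gamma$ times an average of Poisson kernels. Together these facts yield, for $j=0,1$,
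$$
|\partial_\xi^j(W'-1)|\lesssim\frac{\delta^2+|\Gamma|h}{(|\xi|+h)^{2+j}}\lesssim\varepsilon\langle\xi\rangle^{-3/2-j}.
$$
The pressure term in $F$ is supported in $[-2\ell,2\ell]$ and is $O(\varepsilon)$ in $C^1$. This proves part 1.

*Continuity.* If $y_j\to y$ as in part 2, then $z_j\to z$ locally uniformly in $\overline\Pi$. The functions $\omega_j\circ z_j^{-1}$ and $\varphi_j\circ z_j^{-1}$ are uniformly bounded, and they have convergent boundary values on the fixed smooth curve $\partial B$. They are therefore equicontinuous up to that curve. Near $\mathbb R$, the functions $\omega_j$ and $\varphi_j$ are compact by reflection.

Every limit solves the limiting Dirichlet problem, whose bounded solution is unique. Hence $\omega_j$, $\varphi_j$ and their fluxes converge. This proves part 2.

*The drag.* The complex velocity is $W'/z'$. It tends to $1$ at great depth. If $y(-\infty)=0$, then $\mathcal Cy(\xi-iv)\to0$ uniformly in $v$ as $\xi\to-\infty$, so the velocity also tends to $1$ upstream. Thus (2.1) holds.

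By Blasius' theorem, the horizontal force on $B$ is
$$\operatorname{Re}\frac i2\oint\frac{W'^2}{z'}\,d\zeta,$$
with the integral taken counterclockwise around $B'$. Since $1/z'$ is holomorphic in $\Pi$, we may replace $W'^2$ by $W'^2-1=O(|\zeta|^{-2})$ and move the contour to the real axis. The force is then
$$-\frac12\int_{\mathbb R}\frac{(W'^2-1)\,y'}{|z'|^2}\,d\xi .$$
Finally, (2.2) gives $F=W'^2-1+2p|z'|^2$. Adding $-\int p\,\eta'\,dx_1=-\int p\,y'\,d\xi$ proves part 3. ∎
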